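\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator\PP{P}
\DeclareMathOperator\EE{E}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Central limit theorem for random walks in conservative dynamic random environments away from the characteristic speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a nearest-neighbor random walk on $\Z$ whose jump rates are arbitrary bounded local functions of a conservative particle system in equilibrium. We show that the walk always has a deterministic speed, and that it satisfies a functional central limit theorem whenever this speed differs from the characteristic speed of the particle system. No ballisticity, monotonicity or smallness condition is imposed. The result holds at every density for the zero-range process, for the asymmetric exclusion process, and for reversible lattice gases with product equilibrium, which may be non-attractive and non-gradient. For the last class we prove that information spreads at most diffusively in total variation.

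\medskip
\noindent\emph{Keywords and phrases.} Random walks, dynamic random environment, invariance principle, zero-range process, asymmetric exclusion process, lattice gas.

\noindent MSC 2020: 60K37, 60K35, 60F17.
\end{abstract}

\section{Introduction}

A random walk in a dynamic random environment reads its jump rates from a random field that changes with time. When the field is a particle system with a conservation law, the walk represents a tracer carried by a fluid. An excess of mass can then spread or travel but cannot disappear, so the environment has a long memory and the usual mixing arguments do not apply.

Arcanjo, Baldasso, Hil\'ario and dos Santos \cite{ABHS} proved a law of large numbers for walks driven by the zero-range process and by the asymmetric exclusion process. They assume that the walk is fast enough to outrun all the information in the environment. This leaves two questions: what happens for other walks, and are the fluctuations Gaussian? The available central limit theorems for drifted walks in conservative environments \cite{ASV,HuS,HHSST,HKT,CP} use regeneration times. These are built from a description of the environment by particles that individually perform random walks, and neither of the two processes in \cite{ABHS} has such a description in general.

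Let $c$ be the \emph{characteristic speed} of the environment, that is, the speed at which its small perturbations travel. Our main result, Theorem~\ref{t:main}, says that every walk with bounded local rates has a deterministic speed $v$, and that it satisfies a functional central limit theorem if $v\ne c$. The limiting variance is positive under a one-sided ellipticity condition. We apply this to the zero-range process (Corollary~\ref{c:ZR}), the asymmetric exclusion process (Corollary~\ref{c:ASEP}) and reversible lattice gases (Corollary~\ref{c:gas}). In all these models, therefore, non-Gaussian fluctuations can occur only when $v=c$. We do not determine the fluctuations in that case.

Both hypotheses of Theorem~\ref{t:main} concern the environment alone. One says that information stays close to the characteristic direction, and the other is a diffusive bound on a spectral gap. The first turns out to hold for \emph{every} finite-range particle system with finitely many states per site that is reversible for a product measure (Theorem~\ref{t:local}). The proofs use neither regeneration times nor a monotone comparison between different densities.

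\subsection*{Outline of the paper}

Section~\ref{s:setting} contains the model, the results and a comparison with earlier work. Section~\ref{s:overview} divides the proof into steps. In Sections~\ref{s:cross} and~\ref{s:escape} we show that a walk which does not follow the characteristic direction escapes from it with very high probability. Section~\ref{s:clt} derives the limit theorems from this. The hypotheses are checked for the three examples in Section~\ref{s:examples}.

\section{Mathematical setting and main results}\label{s:setting}

\noindent\textbf{Notation.}
We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. A quantity is $O(n^{-\infty})$ if it is $O(n^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) in $n$ if its complement has probability $O(n^{-\infty})$. Such bounds survive unions over polynomially many translates of an event.

\medskip
\noindent\textbf{Constants.}
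The letters $C$ and $\delta$ denote positive constants that may change from line to line. They may depend on the model and on exponents that have been fixed, but not on the scales.

\subsection{The dynamic random environment}

Let $E$ be a countable set, $\nu$ a probability measure on $E$ with full support, and $\mu=\nu^{\otimes\Z}$. Write $(\theta_x\xi)(y)=\xi(x+y)$ for $\xi\in E^\Z$. The environment is a stationary Markov process $\eta=(\eta_t)_{t\in\R}$ on $E^\Z$ with c\`adl\`ag coordinates and one-time marginal $\mu$, whose law is invariant under the shifts $\theta_x$. We denote by $L$ its generator in $L^2(\mu)$.

\medskip
\noindent\textbf{Locality Assumption:}
There are $c\in\R$ and $\zeta_\circ\in(1/2,1)$ such that the history
\[
H_T=\big(\eta_t(x)\colon 0\le t\le T,\ x\ge ct+T^{\zeta_\circ}\big)
\]
satisfies
\begin{equation}\label{e:LOC}
\EE\big\|\PP(H_T\in\cdot\mid\eta_0)-\PP(H_T\in\cdot\mid\eta_0(x),\,x\ge0)\big\|_{\rm TV}=O(T^{-\infty}).
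\end{equation}
The same holds for the processes $\eta_t(-x)$, $\eta_{-t}(x)$ and $\eta_{-t}(-x)$, with $c$ replaced by $-c$, $-c$ and $c$ respectively.

\medskip
For the second assumption, let $\varphi\colon E\to\Z^d$ be a function that has exponential moments of some positive order under $\nu$, and whose differences $\varphi(a)-\varphi(b)$ generate $\Z^d$. It lists the quantities that may be conserved. Let $\cG_n$ be the $\sigma$-field on $E^\Z$ generated by the block sums $\sum_{jn\le x<(j+1)n}\varphi(\xi(x))$, $j\in\Z$.

\medskip
\noindent\textbf{Relaxation Assumption:}
For some such $\varphi$, all $n\in\N$ and all $f$ in the domain of $L$,
\begin{equation}\label{e:REL}
\big\|f-\mu(f\mid\cG_n)\big\|_{L^2(\mu)}^2\le Cn^2\,\langle f,-Lf\rangle_\mu .
\end{equation}

\subsection{The random walk}

Let $\alpha,\beta\colon E^\Z\to[0,\infty)$ depend only on the coordinates in a finite interval $[-R,R]$, and suppose that $\alpha+\beta\le\Lambda<\infty$. Given $\eta$, the walk $X$ starts at the origin at time $0$. At time $t$ it jumps from $x$ to $x+1$ at rate $\alpha(\theta_x\eta_t)$, and to $x-1$ at rate $\beta(\theta_x\eta_t)$. We call it \emph{elliptic} if $\inf\alpha>0$ or $\inf\beta>0$.

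We use the usual graphical construction. Let $\Pi$ be a Poisson process of unit intensity on $\Z\times\R\times[0,\Lambda]$, independent of $\eta$. A point $(x,t,u)\in\Pi$ places a right \emph{arrow} at $(x,t)$ if $u\le\alpha(\theta_x\eta_t)$, and a left arrow if $u>\Lambda-\beta(\theta_x\eta_t)$. The \emph{trajectory} from $(x,s)\in\Z\times\R$ is the c\`adl\`ag path $(X^{x,s}_t)_{t\ge s}$ that starts at $x$ and follows the arrows it meets after time $s$. Then $X=X^{0,0}$. We write $\PP$ for the joint law of $\eta$ and $\Pi$.

\subsection{Results: general setting}

\begin{theorem}\label{t:main}
Suppose that Assumptions~\eqref{e:LOC} and~\eqref{e:REL} hold, with $\zeta_\circ<1/\sqrt2$. Then there is a constant $v\in\R$ such that
\begin{equation}\label{e:LLN}
\lim_{t\to\infty}X_t/t=v\qquad\PP\text{-almost surely.}
\end{equation}
If $v\neq c$, there is $\sigma\in[0,\infty)$ such that, under $\PP$ and as $n\to\infty$,
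\begin{equation}\label{e:CLT}
\Big(\frac{X_{nt}-vnt}{\sqrt n}\Big)_{t\ge0}\Longrightarrow(\sigma B_t)_{t\ge0}
\end{equation}
in the Skorokhod topology, where $B$ is a standard Brownian motion. If moreover the walk is elliptic, then $\sigma>0$.
\end{theorem}

The next theorem is the second half of the proof. It needs no relaxation, and it allows any $\zeta_\circ<1$.

\begin{theorem}\label{t:esc}
Suppose that Assumption~\eqref{e:LOC} holds and that
\begin{equation}\label{e:ESC}
\PP(X_t\le ct)=O(t^{-\infty}).
\end{equation}
Then \eqref{e:LLN} and \eqref{e:CLT} hold for some $v>c$ and $\sigma\in[0,\infty)$. If the walk is elliptic, then $\sigma>0$.
\end{theorem}

\begin{remark}\label{r:main}
Assumption~\eqref{e:REL} cannot be dropped from Theorem~\ref{t:main}. A static i.i.d.\ environment satisfies \eqref{e:LOC} with $c=0$, and a walk in it can have positive speed and non-Gaussian fluctuations \cite{KKS}. Note also that $X_t-\int_0^t(\alpha-\beta)(\theta_{X_s}\eta_s)\,\dd s$ is a martingale with variance at most $\Lambda t$. Hence $\inf(\alpha-\beta)\le v\le\sup(\alpha-\beta)$, which gives a simple sufficient condition for $v\ne c$.
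\end{remark}

\subsection{Results: zero-range process}

Let $E=\N_0$, and let $g\colon\N_0\to[0,\infty)$ satisfy $g(0)=0$ and
\[
0<\Gamma_-\le g(k+1)-g(k)\le\Gamma_+<\infty\qquad\text{for all }k\ge0 .
\]
In the zero-range process, a site holding $k$ particles sends one of them to each of its two neighbors at rate $g(k)/2$. For every density $\rho>0$ there is a reversible product measure $\mu$ whose marginal has mean $\rho$ and is proportional to $\phi^k/(g(1)\cdots g(k))$ for some $\phi>0$ \cite{And}. This is the class of processes studied in \cite{ABHS}.

\begin{proposition}\label{p:ZR}
The zero-range process satisfies \eqref{e:REL}, and it satisfies \eqref{e:LOC} with $c=0$ and any $\zeta_\circ\in(1/2,1)$.
\end{proposition}

\begin{corollary}\label{c:ZR}
At every density $\rho>0$, the walk on the zero-range process satisfies \eqref{e:LLN}. If $v\ne0$ it satisfies \eqref{e:CLT}, with $\sigma>0$ when it is elliptic.
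\end{corollary}

\subsection{Results: asymmetric exclusion process}

Let $E=\{0,1\}$ and $p\in[0,1]$. Each particle attempts to jump to the right at rate $p$ and to the left at rate $q=1-p$. The attempt succeeds if the target is empty. We take $\nu$ to be Bernoulli with parameter $\rho\in(0,1)$; see \cite{Lig}.

\begin{proposition}\label{p:ASEP}
The exclusion process satisfies \eqref{e:REL}, and it satisfies \eqref{e:LOC} with $c=(p-q)(1-2\rho)$ and any $\zeta_\circ\in(2/3,1)$.
\end{proposition}

Since $2/3<1/\sqrt2$, Theorem~\ref{t:main} applies.

\begin{corollary}\label{c:ASEP}
For all $p\in[0,1]$ and $\rho\in(0,1)$, the walk on the exclusion process satisfies \eqref{e:LLN}. If $v\ne(p-q)(1-2\rho)$ it satisfies \eqref{e:CLT}, with $\sigma>0$ when it is elliptic.
\end{corollary}

For example, let $p>1/2$, let $\alpha$ be nondecreasing and let $\beta$ be nonincreasing. The basic coupling shows that $v$ is nondecreasing in $\rho$, whereas $c$ is strictly decreasing. The central limit theorem then holds at all densities with at most one exception.

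\subsection{Results: reversible lattice gases}

Let $E$ be finite. A \emph{reversible system} is a process with generator $L=\sum_{y\in\Z}L_y$, where
\[
L_yf(\xi)=\sum_{\xi'}a(\theta_y\xi,\theta_y\xi')\,[f(\xi')-f(\xi)] .
\]
The sum runs over the configurations $\xi'$ that agree with $\xi$ outside $[y,y+R]$, for some $R\in\N$. The rate $a\ge0$ depends only on the coordinates in $[0,R]$ and satisfies detailed balance with respect to $\nu^{\otimes[0,R]}$.

\begin{theorem}\label{t:local}
Every reversible system satisfies \eqref{e:LOC} with $c=0$ and any $\zeta_\circ\in(1/2,1)$.
\end{theorem}

We call a reversible system a \emph{lattice gas} if the values at two neighboring sites are always exchanged at a positive rate. Other transitions are allowed as well. Examples are exclusion with speed change, including the non-gradient and non-attractive cases, and gases with several species and reversible reactions. Every lattice gas satisfies \eqref{e:REL}; see Section~\ref{ss:rel}.

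\begin{corollary}\label{c:gas}
The walk on a lattice gas satisfies \eqref{e:LLN}. If $v\ne0$ it satisfies \eqref{e:CLT}, with $\sigma>0$ when it is elliptic.
\end{corollary}

\subsection{Related works and discussion of the results}

The closest work is \cite{ABHS}. It gives \eqref{e:LLN} for the zero-range process when $\inf(\alpha-\beta)$ is large enough, and for asymmetric exclusion when $\inf(\alpha-\beta)>1$. Those walks are elliptic and have $v>c$ by Remark~\ref{r:main}. Thus Corollaries~\ref{c:ZR} and~\ref{c:ASEP} give a nondegenerate central limit theorem for all of them, and they remove the drift condition from the law of large numbers. The abstract theorem of \cite{ABHS} has a different decoupling hypothesis and allows non-Markovian environments, so it is not contained in ours.

For symmetric exclusion and for independent random walks, limit theorems were first obtained for large drifts \cite{ASV} and in perturbative regimes \cite{HuS,HHSST}. Hil\'ario, Kious and Teixeira \cite{HKT}, building on \cite{BHT}, proved the law of large numbers at all but two densities, together with a central limit theorem where the speed is nonzero. Conchon-Kerjan, Kious and Rodriguez \cite{CKR} showed that the two densities coincide. Conchon-Kerjan and Palaniappan \cite{CP} then treated independent walks with a drift. They single out asymmetric exclusion as an open case, and they explain why a renewal structure would be delicate there. The works \cite{HKT,CKR,CP} use a walk that depends monotonically on the particle configuration. For central limit theorems in other environments without uniform mixing, see \cite{ABBT}.

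The case $v=c$ is expected to be different. Physical arguments and simulations predict superdiffusive motion in driven systems \cite{DK} and trapping by the environment in diffusive ones \cite{Huv}.

Several of our tools have antecedents. The idea of letting one trajectory obstruct another, used in Section~\ref{ss:back}, comes from \cite{BHT}. Section~\ref{s:escape} uses the Feynman--Kac bound and the equivalence of ensembles from the theory of hydrodynamic limits \cite{KL}. Theorem~\ref{t:local} is an analogue, for whole space-time histories, of the $L^2$ cutoff estimate of \cite{JLQY}. Its proof compares an entropy flux with entropy production, as in \cite{HoS}. The estimate on second-class particles in Section~\ref{ss:asep} is due to Landon and Sosoe \cite{LS}.

\subsection{Basic properties of the construction}\label{ss:basic}

Until the end of Section~\ref{s:clt} we assume \eqref{e:LOC}. We fix $\zeta\in(\zeta_\circ,1)$, with $\zeta<1/\sqrt2$ if $\zeta_\circ<1/\sqrt2$. After a linear change of time we may suppose that $c\in\{-1,0,1\}$. Then \eqref{e:LOC} still holds with some exponent $\zeta'<\zeta$.

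We work in the \emph{moving frame}, in which site $y$ has position $y-ct$ at time $t$. Put
\[
Z^{x,s}_t=X^{x+cs,s}_t-ct,\qquad Z=Z^{0,0}.
\]
Positions are integers at integer times, and the model in this frame is invariant under translations by $\Z^2$. Almost surely no two points of $\Pi$ have the same time coordinate. Hence two trajectories that are ordered at some time stay ordered afterwards.

A random variable is \emph{supported on} a region of the moving frame if it is determined by the arrows in that region. For $r\ge1$ define the future and past regions
\[
F^\pm_r=\{(x,t)\colon t\ge0,\ \pm x\ge r+t^\zeta\},\qquad
P^\pm_r=\{(x,t)\colon t\le0,\ \pm x\ge r+|t|^\zeta\}.
\]

\begin{lemma}[Decoupling]\label{l:dec}
Uniformly over $[0,1]$-valued random variables $f$ supported on $F^\pm_r$ and $f'$ supported on $P^\mp_r$,
\begin{align}
\EE\big|\EE[f\mid\eta_0]-\EE[f\mid\eta_0(x),\,\pm x>0]\big|&=O(r^{-\infty}),\label{e:dep}\\
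\big|\EE[ff']-\EE[f]\EE[f']\big|&=O(r^{-\infty}).\label{e:dec}
\end{align}
\end{lemma}

\begin{proof}
We take the upper signs. For $j\ge0$ let $T_j=2^j\lceil r\rceil$, $t_j=T_j-T_0$ and $b_j=b_{j-1}+\lceil T_j^{\zeta'}\rceil$, where $b_{-1}=1$. Let $H^j$ be the history of $\eta$ on $[b_j,\infty)\times[t_j,t_{j+1}]$.

By the Markov property and \eqref{e:LOC}, the law of $H^j$ given $(\eta_0,H^0,\dots,H^{j-1})$ is within mean total variation distance $O(T_j^{-\infty})$ of a kernel that depends only on $\eta_{t_j}$ at positions at least $b_{j-1}$. These values are part of $H^{j-1}$ when $j\ge1$. Compose the kernels and add the errors. The law of $(H^j)_{j\ge0}$ given $\eta_0$ is then within mean distance $O(r^{-\infty})$ of a law that depends only on $(\eta_0(x))_{x>0}$.

For $t\in[t_j,t_{j+1}]$ and large $r$ we have $b_j+R\le C(t+r)^{\zeta'}\le r+t^\zeta$. So $\EE[f\mid\eta]$ is a function of $(H^j)_{j\ge0}$, and \eqref{e:dep} follows.

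The same argument in reversed time shows that $\EE[f'\mid\eta_0]$ is close to a function of $(\eta_0(x))_{x<0}$. Now $f$ and $f'$ are conditionally independent given $\eta_0$, and $\mu$ is a product measure. This gives \eqref{e:dec}.
\end{proof}

\section{Proof overview}\label{s:overview}

Let $a<b$ be integers. A \emph{rightward crossing} of $[a,b]$ is a piece $(Z'_t)_{t\in[s,s']}$ of any trajectory, seen in the moving frame, such that $Z'_s\le a$, $Z'_{s'}\ge b$ and $Z'_t<b$ for $t\in[s,s')$. We say that it \emph{ends} at time $s'$. Leftward crossings are defined symmetrically. For $a,s\in\Z$ and $m\in\N$, set
\[
\tau^+(a,m,s)=\min\{t\in\N\colon [a,a+m]\text{ is crossed rightwards within }[s,s+t]\},
\]
with $\min\emptyset=\infty$. Define $\tau^-$ in the same way from leftward crossings, and put $\tau^\pm_m=\tau^\pm(0,m,0)$. An initial part of a crossing can be discarded so that the rest stays within distance $1$ of the interval. Hence $\{\tau^\pm(a,m,s)\le t\}$ is supported on $[a-1,a+m+1]\times[s,s+t]$.

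A crossing of $[0,m]$ within $[0,t]$ requires points of $\Pi$ at $m-2t$ prescribed consecutive sites, at increasing times. A Poisson variable with mean $\Lambda t$ is at least $k$ with probability at most $e^{2\Lambda t-k}$. Therefore, with $\lambda=2\Lambda+2$,
\begin{equation}\label{e:speed}
\PP(\tau^\pm_m\le t)\le e^{\lambda t-m},\qquad
\PP\Big(\sup_{s\le t}|Z_s|\ge m\Big)\le2e^{\lambda t-m}\qquad(m,t\in\N).
\end{equation}

The first step gives a time constant in each direction.

\begin{proposition}\label{p:kappa}
There are $\kappa_\pm\in(0,\infty]$ such that $\tau^\pm_m/m\to\kappa_\pm$ in probability, and such that for all $z\in(1,1/\zeta)$ and $\kappa<\kappa_\pm$,
\[
\lim_{m\to\infty}\frac{\EE[\tau^\pm_m\wedge m^z]}m=\kappa_\pm,\qquad
\PP(\tau^\pm_m\le\kappa m)=O(m^{-\infty}).
\]
\end{proposition}

If both constants are infinite, the walk has speed $c$. Otherwise we may suppose that $\kappa_+<\infty$. Rightward crossings are then so frequent that they obstruct leftward ones.

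\begin{proposition}\label{p:back}
If $\kappa_+<\infty$, then $\PP(\tau^-_m\le m^z)=O(m^{-\infty})$ for every $z\in(1,1/\zeta)$.
\end{proposition}

Both propositions hold in static environments too, so they do not exclude traps that hold the walk for a long time. The third step uses relaxation to show that traps dissolve.

\begin{proposition}\label{p:esc}
If $\kappa_+<\infty$, Assumption~\eqref{e:REL} holds and $\zeta<1/\sqrt2$, then \eqref{e:ESC} holds.
\end{proposition}

It remains to prove Theorem~\ref{t:esc}. Under \eqref{e:ESC}, the future of the walk lies between two trajectories that are almost independent of its past. By translation invariance, their expected distance stays equal to their small initial distance. So $Z_{n+m}-Z_n$ can be replaced by an independent copy of $Z_m$ at a small cost in $L^1$. This replacement takes the place of regeneration.

\section{Proof of Propositions \ref{p:kappa} and \ref{p:back}}\label{s:cross}

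\subsection{The time constants}

\begin{lemma}\label{l:dom}
Let $k,m,n,T\in\N$ satisfy $k\le T$ and $k(m+\ell)\le n$, where $\ell=\lceil5T^\zeta\rceil$. Let $\tau^{(1)},\dots,\tau^{(k)}$ be independent copies of $\tau^\pm_m$. Then, uniformly in $k,m,n$,
\[
\PP(\tau^\pm_n\le T)\le\PP\big(\tau^{(1)}+\dots+\tau^{(k)}\le T\big)+O(T^{-\infty}).
\]
\end{lemma}

\begin{proof}
We treat $\tau^+$. Put $a_i=(i-1)(m+\ell)$, $s_0=0$ and $s_i=s_{i-1}+\tau^+(a_i,m,s_{i-1})$. By \eqref{e:speed}, w.o.p.\ none of the gaps $[a_i+m+1,a_{i+1}]$, $i<k$, is crossed within a time interval $[s,s+1]$, $s=0,\dots,T-1$.

On this event, consider a rightward crossing of $[0,n]$ within $[0,T]$. Let $h_i$ be the first time at which it reaches $[a_i+m,\infty)$. It stays to the left of $a_{i+1}$ until time $\lceil h_i\rceil$. By induction $s_i\le\lceil h_i\rceil$, and so $s_k\le T$.

Let $s+t\le T$. The event $\{s_i=s\}$ is supported on $(-\infty,a_i+m+1]\times[0,s]$, and $\{\tau^+(a_{i+1},m,s)=t\}$ is supported on $[a_{i+1}-1,\infty)\times[s,s+t]$. Apply \eqref{e:dec} around the point $(a_i+m+\lfloor\ell/2\rfloor,s)$ with $r=T^\zeta$. This gives
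\[
\PP(s_i=s,\ s_{i+1}=s+t)=\PP(s_i=s)\PP(\tau^+_m=t)+O(T^{-\infty}).
\]
Summing the errors over $i,s,t\le T$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:kappa}]
We omit the sign and write $f(m)=\EE[\tau_m\wedge m^z]/m$. By \eqref{e:speed}, $f(m)\ge1/(4\lambda)$ for large $m$. Fix $M\ge1$, exponents $\zeta<\chi_1<\chi_2<1/z$, and $\varepsilon>0$ with $3\varepsilon<\min\{\chi_1-\zeta,1-z\chi_2\}$.

Let $n$ be large and $n^{\chi_1}\le m\le n^{\chi_2}$. Set $F=f(m)\wedge M$, $T=\lfloor(1-n^{-\varepsilon})Fn\rfloor$ and $k=\lfloor n/(m+\ell)\rfloor$, with $\ell$ as in Lemma~\ref{l:dom}. Then $km\ge(1-n^{-2\varepsilon})n$. Hence a sum of $k$ independent copies of $\tau_m\wedge m^z$ has mean at least $(1-n^{-2\varepsilon})Fn$. By the Chernoff bound for variables in $[0,m^z]$, this sum is at most $T$ with probability at most $\exp(-\delta n^{1-2\varepsilon-z\chi_2})$. Lemma~\ref{l:dom} gives
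\begin{equation}\label{e:lower}
\PP\big(\tau_n\le(1-n^{-\varepsilon})(f(m)\wedge M)\,n\big)=O(n^{-\infty}).
\end{equation}
In particular $f(n)\ge(1-2n^{-\varepsilon})(f(m)\wedge M)$.

Now fix a large $m$ and let $n\to\infty$. We can choose $j=j(n)\in\N$ so that $\chi=(\log m/\log n)^{1/j}$ tends to $(\chi_1+\chi_2)/2$. The last inequality applies to consecutive terms of the sequence $n_i=\lfloor m^{\chi^{-i}}\rfloor$, which runs from $n_0=m$ to $n_j=n$. Thus
\[
\liminf_{n\to\infty}f(n)\ge(1-Cm^{-\varepsilon})(f(m)\wedge M).
\]
Letting $m\to\infty$ and then $M\to\infty$ shows that $f$ has a limit $\kappa_\pm\in(0,\infty]$. The tail bound now follows from \eqref{e:lower}.

If $\kappa_\pm=\infty$, the tail bound gives convergence in probability. Otherwise $(\tau_m\wedge m^z)/m-\kappa_\pm$ has mean tending to $0$, and so does its negative part. It therefore tends to $0$ in $L^1$. In both cases $\tau_m/m\to\kappa_\pm$ in probability, so $\kappa_\pm$ does not depend on $z$.
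\end{proof}

\subsection{Leftward crossings}\label{ss:back}

Fix $m\in\N$ and write $e(s)=s+\tau^+(0,m,s)$ for $s\in\Z$.

\begin{lemma}\label{l:block}
If $[0,m]$ is crossed leftwards within $[0,T]$, there are times $0\le t_1\le t_2\le T$ such that $[0,m]$ is crossed leftwards within $[t_1-1,t_2]$, and $e(s)\notin[t_1+1,t_2)$ for all $s\in\Z$.
\end{lemma}

\begin{proof}
Let $Z'$ be the leftward crossing, let $t_2$ be the time at which it ends, and let $t_1$ be the supremum of the times at which $Z'\ge m$. The first claim is clear. If $e(s)$ is finite, some rightward crossing ends in $(e(s)-1,e(s)]$. It thus suffices to show that no rightward crossing ends in $(t_1,t_2)$.

Suppose that $(Z''_t)_{t\in[u,u']}$ does. If $u\ge t_1$, then $Z''_u\le0<Z'_u$. If $u<t_1$, there is $t\in[u,t_1]$ with $Z'_t\ge m>Z''_t$. In both cases the order of the two trajectories gives $Z'_{u'}\ge Z''_{u'}\ge m$. This contradicts $u'>t_1$.
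\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:back}]
Write $\pi(m,u)=\PP(\tau^-_m\le u)$, and fix $z'\in(z,1/\zeta)$.

\emph{Step 1: $\pi(m,Mm)\to0$ for every $M\in\N$.}
Let $d=\lfloor m/(20\lambda)\rfloor$. By \eqref{e:speed} and Proposition~\ref{p:kappa}, the following two events have probability tending to one:
\begin{itemize}
\item $[0,m]$ is not crossed leftwards within $[s,s+10d]$ for any integer $s\in[-1,Mm]$;
\item $|e(s)-s-\kappa_+m|\le d$ for all $s\in d\Z$ with $|s|\le(M+\kappa_++1)m$.
\end{itemize}
The second one involves a bounded number of values of $s$. Suppose that both occur and that $\tau^-_m\le Mm$. By the first, the times in Lemma~\ref{l:block} satisfy $t_2-t_1\ge10d-2$. By the second, $e$ takes a value in every closed subinterval of $[0,Mm]$ of length $3d$. This contradicts the lemma.

\emph{Step 2: a recursion.}
Let $u\in[m,m^{z'}]$ be an integer, and suppose that $[0,3m]$ is crossed leftwards within $[0,27u]$. Apply Lemma~\ref{l:block} to this interval, and choose $j\in\{1,\dots,28\}$ with $(j-1)u<t_1+1\le ju$. If $t_2\le(j+1)u$, the interval is crossed leftwards within $[(j-2)u,(j+1)u]$. Otherwise $\tau^+(0,3m,ju)>u$. Lemma~\ref{l:dom} with $k=2$, Proposition~\ref{p:kappa} and Markov's inequality give, for large $m$,
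\begin{equation}\label{e:rec}
\pi(3m,27u)\le28\big[\pi(3m,3u)+\PP(\tau^+_{3m}>u)\big]\le28\,\pi(m,3u)^2+C_1\frac mu .
\end{equation}

Fix an integer $M\ge200C_1$. By Step~1 we can fix a large $m_0$ with $\pi(m_0,3Mm_0)\le1/100$. Put
\[
m_i=3^im_0,\qquad u_i=\min\{9^iMm_0,\lfloor m_i^{z'}\rfloor\}.
\]
Since $1<z'<2$, we have $u_i\ge Mm_i$ and $u_{i+1}\le9u_i$, and $u_i=\lfloor m_i^{z'}\rfloor$ for large $i$. By \eqref{e:rec} and induction, $\pi(m_i,3u_i)\le1/100$ for every $i$.

\emph{Step 3: conclusion.}
For large $n$ let $T=\lfloor n^z\rfloor$, and let $i$ be the least index with $u_i\ge T$. Then $m_i$ is of order $n^{z/z'}$, which is much larger than $T^\zeta$. Lemma~\ref{l:dom} with $k=\lfloor n/(2m_i)\rfloor$ gives $\pi(n,T)\le100^{-k}+O(T^{-\infty})=O(n^{-\infty})$.
\end{proof}

\section{Proof of Proposition \ref{p:esc}}\label{s:escape}

We show that, for most times in $[0,T]$, a whole window around the origin of the moving frame is free of traps. The walk must then leave the window, and by Proposition~\ref{p:back} it leaves to the right.

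\subsection{Scales and traps}

Since $\zeta^2<1/2$ and $2\zeta<3/2$, there are exponents with
\[
0<a<a'<\tfrac12<\zeta<\gamma<b<1,\qquad b\zeta<a,\qquad b+\gamma<1+a .
\]
For a large integer $T$, put
\[
m=\lfloor T^a\rfloor,\qquad n=\lfloor T^{a'}\rfloor,\qquad G=\lfloor T^\gamma\rfloor,\qquad u=\lfloor T^b\rfloor .
\]
Note that $u$ is of order $m^{b/a}$, with $1<b/a<1/\zeta$. Consider the event
\[
A=\{\tau^+(-m,4m,0)>u\}\cup\{\tau^-(-m,m,0)\le u\}\cup\{\tau^-(2m,m,0)\le u\}.
\]
Propositions~\ref{p:kappa} and~\ref{p:back} give $\PP(A)\le Cm/u$. On $A^c$ the walk stays to the right of $-m$ during $[0,u]$. It is therefore pushed to $3m$ by the rightward crossing, and it does not return to $2m$. Thus $Z_u>2m$ on $A^c$.

Let $h(\xi)=\PP(A\mid\eta_0=\xi)$, and let $\tilde h$ be the conditional expectation of $h$ under $\mu$ given the coordinates in $[-6m,6m]$. The event $A$ is supported on $[-m-1,3m+1]\times[0,u]$, and $u^\zeta\le m$. Apply \eqref{e:dep} with $r=m$, once from each side. As $\mu$ is a product measure, we obtain
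\begin{equation}\label{e:htilde}
\mu(|h-\tilde h|)=O(T^{-\infty}),\qquad\mu(\tilde h)\le Cm/u .
\end{equation}

For $s\ge0$ let $J_s=\{j\in\Z\colon|jm-c\lfloor s\rfloor|\le2G\}$, so that $|J_s|\le5G/m$. Define
\[
W_s(\xi)=\max_{j\in J_s}h(\theta_{jm}\xi),\qquad
I_s=\1\{|Z_s|\le G,\ Z_{s+u}-Z_s<m\}.
\]
Let $\cF_s$ be generated by $\eta$ and $\Pi$ up to time $s$. If $|Z_s|\le G$, then $j=\lfloor X_s/m\rfloor$ belongs to $J_s$. The walk then stays to the right of $X^{jm,s}$, so $I_s=1$ forces the translate of $A$ to site $jm$ and time $s$ to occur. By the Markov property,
\begin{equation}\label{e:IW}
\EE[I_s\mid\cF_s]\le W_s(\eta_s).
\end{equation}

\subsection{Traps are absent most of the time}

The next lemma says that fixing the conserved quantities does not make traps much more likely.

\begin{lemma}\label{l:ens}
Let $\varepsilon\in(0,1)$, and let $f\colon E^\Z\to[0,1]$ depend only on the coordinates in an interval $\Delta$ with at most $13m$ sites. Then $\mu(f\mid\cG_n)\le C_\varepsilon\,\mu(f)^{1-\varepsilon}$ outside a set of $\mu$-measure $O(T^{-\infty})$.
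\end{lemma}

\begin{proof}
The interval meets at most two blocks. Outside a set of measure $Ce^{-\delta n/m}$, the sum $N$ of $\varphi$ over each of them satisfies $|N/n-\nu(\varphi)|\le m^{-1/2}$. For such a block, choose $w\in\R^d$ with $|w|\le Cm^{-1/2}$ so that $\varphi$ has mean $N/n$ under the tilted law $\nu_w\propto e^{w\cdot\varphi}\nu$. Conditioning on the block sum gives the same law for $\nu_w$ as for $\nu$.

Let $S_k$ be a sum of $k$ independent copies of $\varphi$ under $\nu_w$. The conditional law of $k\le n/2$ coordinates of the block has density at most
\[
\frac{\sup_y\PP(S_{n-k}=y)}{\PP(S_n=N)}\le C
\]
with respect to $\nu_w^{\otimes k}$. Here we used the local limit theorem, which is uniform for $w$ near $0$. For $k\le13m$, the density of $\nu_w^{\otimes k}$ with respect to $\nu^{\otimes k}$ has $L^{1/\varepsilon}$ norm at most $\exp(C_\varepsilon k|w|^2)$, which is bounded. The blocks are independent, so the conditional law on $\Delta$ has a density bounded in $L^{1/\varepsilon}(\mu)$. H\"older's inequality finishes the proof.
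\end{proof}

\begin{lemma}\label{l:avg}
With overwhelming probability, $\int_0^TW_s(\eta_s)\,\dd s\le T/20$.
\end{lemma}

\begin{proof}
Define $\tilde W_s$ like $W_s$, with $\tilde h$ in place of $h$, and put $V_s=\tilde W_s-\mu(\tilde W_s\mid\cG_n)$. Fix $0<\varepsilon<b-\gamma$. By Lemma~\ref{l:ens} and \eqref{e:htilde}, outside a set of $\mu$-measure $O(T^{-\infty})$,
\[
\mu(\tilde W_s\mid\cG_n)\le C\,\frac Gm\Big(\frac mu\Big)^{1-\varepsilon}\le\frac1{100}.
\]
By stationarity, \eqref{e:htilde} and Markov's inequality, it remains to show that $\int_0^TV_s(\eta_s)\,\dd s\le T/100$ w.o.p.

Let $f$ be in the domain of $L$ with $\mu(f^2)=1$. Write $\bar f=\mu(f\mid\cG_n)$ and $D=\langle f,-Lf\rangle_\mu$. Since $|V_s|\le1$ and $\mu(V_s\mid\cG_n)=0$, Assumption~\eqref{e:REL} gives
\[
\mu(V_sf^2)=\mu\big(V_s(f^2-\bar f^2)\big)\le2\|f-\bar f\|_{L^2(\mu)}\le Cn\sqrt D .
\]
Hence $\langle f,(L+\omega V_s)f\rangle_\mu\le Cn^2\omega^2$ for every $\omega>0$, and so $e^{L+\omega V_s}$ has norm at most $e^{Cn^2\omega^2}$ on $L^2(\mu)$. This does not require reversibility. Since $V_s$ depends on $s$ only through $\lfloor s\rfloor$, the Feynman--Kac formula yields
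\[
\PP\Big(\int_0^TV_s(\eta_s)\,\dd s>\frac T{100}\Big)\le\exp\Big(-\frac{\omega T}{100}+Cn^2\omega^2T\Big).
\]
Taking $\omega$ to be a small multiple of $n^{-2}$ gives the bound $e^{-\delta T/n^2}=O(T^{-\infty})$.
\end{proof}

\subsection{Proof of Proposition \ref{p:esc}}

Let $k=\lfloor T/u\rfloor$. For $r\in[0,u)$ put
\[
N(r)=\sum_{i=0}^{k-1}I_{r+iu},\qquad N'(r)=\sum_{i=0}^{k-1}W_{r+iu}(\eta_{r+iu}).
\]
By \eqref{e:IW} and Azuma's inequality, $\PP(N(r)-N'(r)\ge k/8)\le e^{-\delta k}$. So w.o.p.\ the set of $r$ for which this event occurs has Lebesgue measure at most $u/4$. By Lemma~\ref{l:avg}, w.o.p.\ $\int_0^uN'(r)\,\dd r\le ku/16$, and then $\{r\colon N'(r)>k/8\}$ has measure at most $u/2$. Thus w.o.p.\ there is $r$ with $N(r)\le k/4$.

By Proposition~\ref{p:back}, w.o.p.\ no interval $[x-m,x]$ with integer $|x|\le G$ is crossed leftwards within $[s,s+u+1]$, for any $s=0,\dots,T$. In that case $Z_{s+u}-Z_s\ge-2m$ for every real $s\in[0,T]$ with $|Z_s|\le G$. If these events occur and $|Z_t|\le G$ for all $t\le2T$, then
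\[
2G\ge Z_{r+ku}-Z_r\ge\tfrac34km-\tfrac14k\cdot2m=\tfrac14km .
\]
This is impossible for large $T$, because $1+a-b>\gamma$.

So w.o.p.\ the walk leaves $[-G,G]$ by time $2T$. Since $\gamma>\zeta$, Proposition~\ref{p:back} also shows that w.o.p.\ neither $[-G,0]$ nor $[0,G]$ is crossed leftwards within $[0,3T]$. Hence w.o.p.\ $Z_t>0$ for all $t\in[2T,3T]$, which proves \eqref{e:ESC}.\qed

\section{Proof of Theorems \ref{t:main} and \ref{t:esc}}\label{s:clt}

In Sections~\ref{ss:sand}--\ref{ss:pos} we assume \eqref{e:LOC} and \eqref{e:ESC} and prove Theorem~\ref{t:esc}.

\subsection{Separating the past from the future}\label{ss:sand}

\begin{lemma}\label{l:conf}
For each $\gamma<1$, w.o.p.\ in $n$ we have $\inf_{t\in[n-1,n]}Z_t>n^\gamma$. Moreover, uniformly in $x\in\Z$ and $n\in\N_0$, as the integer $r$ tends to infinity,
\begin{align}
\PP\big(Z_t<t^\zeta-r\text{ for some }t\ge0\big)&=O(r^{-\infty}),\label{e:fut}\\
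\PP\big(Z_n=x,\ Z_t>x+2r-(n-t)^\zeta\text{ for some }t\in[0,n]\big)&=O(r^{-\infty}).\label{e:past}
\end{align}
\end{lemma}

\begin{proof}
Let $s=\lfloor n^\varepsilon\rfloor$ with $\varepsilon>0$ small. By \eqref{e:ESC} and \eqref{e:speed}, w.o.p.\ every trajectory started in $\Z^2\cap([-n^2,n^2]\times[0,n])$ advances by at least $1$ in time $s$, and stays within distance $s^2$ of its starting position during that time. Also $|Z|\le n^2$ on $[0,n]$ w.o.p. Then $Z_t\ge\lfloor t/s\rfloor-s^2$ for all $t\le n$, which gives the first claim. Using that claim when $j\ge\sqrt r$ and \eqref{e:speed} otherwise, we get
\begin{equation}\label{e:two}
\PP\Big(\inf_{t\in[j-1,j]}Z_t\le3j^\zeta-r\Big)=O\big((j+r)^{-\infty}\big),\qquad j\in\N,\ r\in\N_0 .
\end{equation}
Summing over $j$ proves \eqref{e:fut}.

Put $y_j=x+r-\lceil2j^\zeta\rceil$. By \eqref{e:two} and \eqref{e:speed}, w.o.p.\ in $r$ the following holds for all $j\in\N$. The trajectory from $(y_j,n-j)$ is at most $y_j+r+j^\zeta\le x+2r-j^\zeta$ during $[n-j,n-j+1]$, and it is larger than $x$ at time $n$. If in addition $Z_n=x$, then $Z$ lies to the left of each of these trajectories with $j\le n$. This proves \eqref{e:past}.
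\end{proof}

Given a large integer $r$, put $y^-=\lceil2r^{2\zeta}\rceil$ and $y^+=r^3$. For $m\in\N_0$ define $U_m=(U^-_m,U^+_m)$ by
\[
U^\pm_m=Z^{y^\pm,r^2}_m\quad\text{if }m\ge r^2,\qquad U^\pm_m=\pm r^3\quad\text{if }m<r^2 .
\]
In the first case $U^\pm_m$ has the law of $y^\pm+Z_{m-r^2}$. In both cases, therefore,
\begin{equation}\label{e:gap}
U^-_m\le U^+_m,\qquad\EE[U^+_m-U^-_m]\le2r^3 .
\end{equation}
We write $U_m(x,n)$ for the same pair computed with $(x,n)\in\Z^2$ as the origin.

\begin{lemma}\label{l:sand}
The following bounds are uniform in $x\in\Z$ and $m,n\in\N_0$.
\begin{enumerate}
\item[a)] W.o.p.\ in $r$, $\ U^-_m(x,n)\le Z^{x,n}_{n+m}-x\le U^+_m(x,n)$.
\item[b)] For every event $A\subset\{Z_n=x\}$ determined by $(Z_t)_{t\le n}$ and every $f\colon\Z^2\to[0,1]$,
\[
\big|\EE[\1_Af(U_m(x,n))]-\PP(A)\EE f(U_m)\big|=O(r^{-\infty}),
\]
uniformly also in $A$ and $f$.
\end{enumerate}
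\end{lemma}

\begin{proof}
By \eqref{e:two} and \eqref{e:speed}, w.o.p.\ $Z_{r^2}\ge y^-$ and $\sup_{t\le r^2}|Z_t|\le r^3$. The order of trajectories gives a).

For b) we may assume that $m\ge r^2$. By \eqref{e:fut}, w.o.p.\ both trajectories that define $U_m$ satisfy, for all $t\ge r^2$,
\[
Z^{y^\pm,r^2}_t\ge y^--r+(t-r^2)^\zeta\ge4r+t^\zeta .
\]
The last step uses $2\zeta>1$. So, after a change on an event of probability $O(r^{-\infty})$, the variable $f(U_m(x,n))$ is supported on $(x+3r,n)+F^+_r$. By \eqref{e:past}, after a similar change $\1_A$ is supported on $(x+3r,n)+P^-_r$. Now apply \eqref{e:dec}.
\end{proof}

\begin{corollary}\label{c:coup}
Fix $\varepsilon\in(0,1/3)$ and $j\in\N$. Let $0\le n_1\le\dots\le n_j=n\le N$ and $0\le m\le N$ be integers, and take $r=\lceil N^{\varepsilon/3}\rceil$. On an extension of the probability space there is a copy $(U^-,Z',U^+)$ of $(U^-_m,Z_m,U^+_m)$, independent of $(Z_{n_1},\dots,Z_{n_j})$, such that
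\begin{equation}\label{e:coup}
U^-\le Z_{n+m}-Z_n\le U^+\ \text{ w.o.p.\ in }N,\qquad\EE|Z_{n+m}-Z_n-Z'|\le CN^\varepsilon .
\end{equation}
\end{corollary}

\begin{proof}
Write $V=(Z_{n_1},\dots,Z_{n_j})$. By \eqref{e:speed}, w.o.p.\ all coordinates of $V$, of $U_m$ and of $U_m(Z_n,n)$ lie in $[-N^2,N^2]$. Sum Lemma~\ref{l:sand}b) over these polynomially many values. This shows that the law of $(V,U_m(Z_n,n))$ is within total variation distance $O(N^{-\infty})$ of the product of the laws of $V$ and $U_m$.

A maximal coupling, performed conditionally on $V$, gives a copy $(U^-,U^+)$ of $U_m$ that is independent of $V$ and equal to $U_m(Z_n,n)$ w.o.p. Sample $Z'$ from the conditional law of $Z_m$ given $U_m=(U^-,U^+)$. By Lemma~\ref{l:sand}a) and a union bound over $|x|\le N^2$, both $Z_{n+m}-Z_n$ and $Z'$ lie in $[U^-,U^+]$ w.o.p. The $L^1$ bound follows from \eqref{e:gap}. On the exceptional event we use \eqref{e:speed} and the Cauchy--Schwarz inequality.
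\end{proof}

\subsection{Moment estimates}

Put $\bar Z_n=Z_n-\EE Z_n$, and let $\|\cdot\|_p$ be the norm of $L^p(\PP)$.

\begin{lemma}\label{l:rough}
For all $p\ge1$ and $\varepsilon\in(0,1/3)$ we have $\|\bar Z_N\|_p\le CN^{2/3+\varepsilon}$.
\end{lemma}

\begin{proof}
Write $N=m_1+\dots+m_k$ with $k\le N^{2/3}$ and $m_i\le2N^{1/3}$, and take $r$ as in Corollary~\ref{c:coup}. Let $\Sigma^\pm$ be a sum of independent copies of $U^\pm_{m_1},\dots,U^\pm_{m_k}$. Using the first part of \eqref{e:coup} $k$ times gives, uniformly in $y$,
\[
\PP(Z_N\ge y)\le\PP(\Sigma^+\ge y)+O(N^{-\infty}),\qquad
\PP(Z_N\le y)\le\PP(\Sigma^-\le y)+O(N^{-\infty}).
\]
By \eqref{e:speed}, truncating the summands at $\pm CN^{1/3}$ changes their laws and their means by $O(N^{-\infty})$. Hoeffding's inequality then shows that $|\Sigma^\pm-\EE\Sigma^\pm|\le N^{2/3+\varepsilon}$ w.o.p. By \eqref{e:gap}, $\EE\Sigma^+-\EE\Sigma^-\le CN^{2/3+\varepsilon}$. So w.o.p.\ $Z_N$ lies in a deterministic interval of length $CN^{2/3+\varepsilon}$. Together with \eqref{e:speed} this proves the lemma.
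\end{proof}

We will use an elementary fact about sequences. For $0<\chi<1$,
\begin{equation}\label{e:add}
|a_{n+m}-a_n-a_m|\le C(n+m)^\chi\ \text{ for all }n,m\quad\Longrightarrow\quad a_n=an+O(n^\chi)\ \text{ for some }a .
\end{equation}
Indeed, $\lim_j2^{-j}a_{2^jn}$ exists, is within $Cn^\chi$ of $a_n$, and is additive in $n$.

\begin{lemma}\label{l:mom}
There are $w>0$ and $\sigma\in[0,\infty)$ such that, for every $\varepsilon>0$,
\[
\EE Z_n=wn+O(n^\varepsilon),\qquad\|\bar Z_n\|_2^2=\sigma^2n+O(n^{19/20}),\qquad\|\bar Z_n\|_3\le C\sqrt n .
\]
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{e:coup} and \eqref{e:add}. By Lemma~\ref{l:rough}, $|Z_n-wn|\le n^{3/4}$ w.o.p. By Lemma~\ref{l:conf}, $Z_n>n^{4/5}$ w.o.p. Hence $w>0$.

Apply Corollary~\ref{c:coup} with $N=n+m$ and write
\[
\bar Z_{n+m}=\bar Z_n+\bar Z'+\Delta,
\]
where $\bar Z'$ is a copy of $\bar Z_m$ that is independent of $\bar Z_n$. Then $\|\Delta\|_1\le CN^\varepsilon$, and $\|\Delta\|_p\le CN^{2/3+\varepsilon}$ by Lemma~\ref{l:rough}. Interpolation between these bounds gives $\|\Delta\|_3\le CN^\chi$, where $\chi$ tends to $4/9$ as $p\to\infty$ and $\varepsilon\to0$. In particular,
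\begin{equation}\label{e:Delta}
\|\Delta\|_3\le CN^{9/20}.
\end{equation}

With $s_n=\|\bar Z_n\|_2$, this gives $|s_{n+m}-(s_n^2+s_m^2)^{1/2}|\le CN^{9/20}$. Let $A_j=\max_{1\le n\le2^j}s_n/\sqrt n$. Splitting each $N\in(2^{j-1},2^j]$ into two nearly equal parts yields $A_j\le A_{j-1}+C2^{-j/20}$. So $s_n\le C\sqrt n$. It follows that $|s_{n+m}^2-s_n^2-s_m^2|\le CN^{19/20}$, and \eqref{e:add} gives the second estimate.

Finally, let $A'_j=\max_{n\le2^j}\|\bar Z_n\|_3$. By independence and the bound on $s_n$,
\[
\EE|\bar Z_n+\bar Z'|^3\le\|\bar Z_n\|_3^3+\|\bar Z_m\|_3^3+CN^{3/2}.
\]
With \eqref{e:Delta} we get $A'_j\le2^{1/3}A'_{j-1}+C2^{j/2}$, and hence $A'_j\le C2^{j/2}$.
\end{proof}

\subsection{The limit theorems}

Let $v=c+w$, so that $X_t-vt=Z_t-wt$. By \eqref{e:speed} and a union bound over starting points, w.o.p.\ in $N$,
\begin{equation}\label{e:osc}
|Z_t-Z_n|\le CN^{1/4}\qquad\text{for all integers }0\le n\le N\text{ and all }t\in[n,n+N^{1/4}].
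\end{equation}
Since also $|Z_n-wn|\le n^{3/4}$ w.o.p., the Borel--Cantelli lemma gives \eqref{e:LLN}.

We now use Corollary~\ref{c:coup} with $\varepsilon=1/10$. Split $N$ into $k=\lfloor N^{1/4}\rfloor$ nearly equal parts $m_1,\dots,m_k$. By \eqref{e:coup}, the $L^1$ Wasserstein distance between $\bar Z_N$ and a sum of independent copies of $\bar Z_{m_1},\dots,\bar Z_{m_k}$ is at most $CkN^\varepsilon=o(\sqrt N)$. By Lemma~\ref{l:mom} and Lyapunov's theorem, $(Z_N-wN)/\sqrt N$ converges in law to a centered Gaussian with variance $\sigma^2$. Corollary~\ref{c:coup} with general $j$ shows that successive increments are asymptotically independent and Gaussian. So the finite-dimensional distributions in \eqref{e:CLT} converge.

For tightness, the first part of \eqref{e:coup} and Lemma~\ref{l:mom} give, for $n\le N$ and $\lfloor N^{1/4}\rfloor\le m\le N$,
\[
\|Z_{n+m}-Z_n-wm\|_3\le\|U^-_m-wm\|_3+\|U^+_m-wm\|_3+C\le C(\sqrt m+N^\varepsilon)\le C\sqrt m .
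\]
By Kolmogorov's criterion, the diffusively rescaled linear interpolations of $Z_t-wt$ on the grid $\lfloor N^{1/4}\rfloor\N_0$ are tight. By \eqref{e:osc} they are uniformly close to the rescaled walk. This proves \eqref{e:CLT}.

\subsection{Positivity of the variance}\label{ss:pos}

Let $b_n$ be an integer median of $Z_n$. The next two lemmas together show that $\sigma>0$ for an elliptic walk, and so they complete the proof of Theorem~\ref{t:esc}.

\begin{lemma}
If $\sigma=0$, the sequence $(Z_n-b_n)_{n\ge0}$ is tight.
\end{lemma}

\begin{proof}
Let $\psi_n(\omega)=\EE e^{i\omega Z_n}$, and let $Y_n$ be the difference of two independent copies of $Z_n$. For a universal constant $C_0$,
\[
D_n:=\EE|Y_n|^{1/2}=C_0\int_\R\big(1-|\psi_n(\omega)|^2\big)|\omega|^{-3/2}\,\dd\omega .
\]
By symmetrization, $\PP(|Z_n-b_n|\ge y)\le2\PP(|Y_n|\ge y)$. So it suffices to show that $D^*_n=\max_{m\le n}D_m$ is bounded. The same inequality gives $\EE|Z_n-b_n|^{1/4}\le2\sqrt{D_n}$.

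Let $0<|\omega|\le1$. For each $x$ we apply Lemma~\ref{l:sand} with
\[
r=r(x)=r_0+\big\lceil(|\omega|^{-1}+|x-b_n|)^{1/12}\big\rceil,
\]
where $r_0$ is a large fixed integer. On $\{Z_n=x\}$, replace $Z_{n+m}-x$ by $U^-_m(x,n)$. On the event in part a), this changes $e^{i\omega(Z_{n+m}-x)}$ by at most $2\wedge|\omega|(U^+_m-U^-_m)(x,n)$. Apply part b) both to this error and to the main term. Then use \eqref{e:gap}, and replace $U^-_m$ by $Z_m$ in the same way. We obtain
\[
\Big|\EE\big[\1\{Z_n=x\}e^{i\omega(Z_{n+m}-x)}\big]-\PP(Z_n=x)\psi_m(\omega)\Big|
\le C|\omega|\,r(x)^3\,\PP(Z_n=x)+Cr(x)^{-24}.
\]
Since $\sum_xr(x)^{-24}\le C|\omega|$, summing over $x$ gives
\[
|\psi_{n+m}(\omega)-\psi_n(\omega)\psi_m(\omega)|\le C|\omega|^{3/4}\big(1+\sqrt{D_n}\big).
\]
Iterate this to compare $\psi_{kn}$ with $\psi_n^k$, and integrate. The function $|\omega|^{3/4-3/2}$ is integrable near $0$, and the region $|\omega|>1$ contributes a constant. Hence, for independent copies $Y^{(i)}_n$ of $Y_n$,
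\[
D_{kn}+Ck\big(1+\sqrt{D^*_{kn}}\big)\ge\EE\Big|\sum_{i=1}^kY^{(i)}_n\Big|^{1/2}
\ge\delta\,\EE\Big(\sum_{i=1}^k\big(Y^{(i)}_n\big)^2\Big)^{1/4}\ge\delta k^{1/4}D_n .
\]
The last two steps are Khintchine's inequality and concavity, and $\delta$ is universal.

Fix $k\ge2$ with $\delta k^{1/4}\ge2k^{6/25}$. If $D^*$ were unbounded, we would get $D^*_{kn}\ge k^{6/25}D^*_n$ for all large $n$. Then $D^*_n$ would grow at least like $n^{6/25}$ along a geometric sequence. But when $\sigma=0$, Lemma~\ref{l:mom} gives $D^*_n\le Cn^{19/80}$, and $19/80<6/25$.
\end{proof}

\begin{lemma}
If the walk is elliptic, the sequence $(Z_n-b_n)_{n\ge0}$ is not tight.
\end{lemma}

\begin{proof}
This proof does not use \eqref{e:ESC}, so by reflection we may assume that $\inf\alpha>0$. Suppose that for some $K\in\N$ we have $\PP(|Z_n-b_n|>K)\le1/100$ for all $n$. Comparing $Z$ with the trajectory from $(b_n+K,n)$ gives
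\begin{equation}\label{e:med}
b_{n+m}\le b_n+b_m+2K .
\end{equation}

Fix $N\in\N$. For $n\le N$ let $f_n(x)=\PP(Z^{x,n}_N>b_N\mid\eta)$, which is nondecreasing in $x$. Let $\mathcal H_n$ be generated by the whole of $\eta$ and by $\Pi$ up to time $n$. Then $M_n=f_n(Z_n)$ is an $(\mathcal H_n)$-martingale with values in $[0,1]$ and mean at most $1/2$.

Let $n<N$ and $y=b_n+b_1+5K+1$. By \eqref{e:med}, $y+b_{N-n-1}-K>b_N$, so $\EE f_{n+1}(y)\ge99/100$. By Markov's inequality, the $\mathcal H_n$-measurable event
\[
\{M_n\le2/3\}\cap\{Z_n\ge b_n-K\}\cap\{f_{n+1}(y)\ge9/10\}
\]
has probability at least $1-\frac34-\frac1{100}-\frac1{10}>0$. Given $\mathcal H_n$, with probability at least $\delta$ the walk makes $|b_1|+6K+2$ jumps to the right and none to the left during $(n,n+1]$. When both events occur, $Z_{n+1}\ge y$, and hence $M_{n+1}-M_n\ge1/5$. Therefore
\[
1\ge\sum_{n<N}\EE(M_{n+1}-M_n)^2\ge\delta N
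\]
with $\delta$ independent of $N$, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Suppose that $\kappa_+=\kappa_-=\infty$. For every $\varepsilon>0$, Proposition~\ref{p:kappa} gives
\[
\PP\Big(\sup_{t\le n}|Z_t|\ge\varepsilon n\Big)\le\PP\big(\tau^+_{\lfloor\varepsilon n\rfloor}\le n\big)+\PP\big(\tau^-_{\lfloor\varepsilon n\rfloor}\le n\big)=O(n^{-\infty}).
\]
So \eqref{e:LLN} holds with $v=c$, and nothing more is claimed in this case. If $\kappa_+<\infty$, Proposition~\ref{p:esc} and Theorem~\ref{t:esc} give all the conclusions, with $v>c$. The case $\kappa_-<\infty$ follows by reflecting space, which preserves both assumptions and ellipticity.\qed

\section{Proof of Theorem \ref{t:local} and Propositions \ref{p:ZR} and \ref{p:ASEP}}\label{s:examples}

In this section we use the original coordinates and the original unit of time. Each of the three classes of environments is closed under reflection of space and under reversal of time. For exclusion, each of these operations exchanges $p$ and $q$. It is therefore enough to prove the bound \eqref{e:LOC} itself.

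\subsection{Relaxation}\label{ss:rel}

By the Efron--Stein inequality, $\|f-\mu(f\mid\cG_n)\|^2_{L^2(\mu)}$ is at most a sum over blocks. Each term is the mean conditional variance of $f$ given the sum over that block and the configuration outside it. So \eqref{e:REL} holds if $\langle f,-Lf\rangle_\mu$ dominates a sum of Dirichlet forms, one for each block, that have spectral gap at least $\delta n^{-2}$ for every value of the block sum.

For the zero-range process take $\varphi(k)=k$. The gap is the main theorem of \cite{LSV}. It requires that $g$ have bounded increments and that $g(k+k_0)-g(k)$ be bounded below by a positive constant for some $k_0$, and both conditions hold here. The usual formula for the Dirichlet form is valid on the whole domain of $L$ by \cite{Set}.

For exclusion and for lattice gases, let $\varphi$ list the indicators of all the elements of $E$ but one. For local $f$,
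\[
\langle f,-Lf\rangle_\mu\ge\delta\sum_x\mu\big((f(\xi^{x,x+1})-f(\xi))^2\big),
\]
where $\xi^{x,x+1}$ is $\xi$ with the values at $x$ and $x+1$ exchanged. Random adjacent transpositions on $n$ sites have the same gap as a single random walk \cite{CLR}, which is of order $n^{-2}$. This proves \eqref{e:REL} for local functions, and these form a core \cite{Lig}.

\subsection{Locality of reversible systems}

We first work on a finite interval $[-N,N]$, keeping only the operators $L_y$ that act inside it. The product measure, still denoted by $\mu$, is reversible for this chain. Write $\eta_t^{<x}$ and $\eta_t^{\ge x}$ for the two parts of the configuration, and $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information.

\begin{lemma}\label{l:info}
Let $T\ge1$, $b\in\N$ and $N\ge b+R$. Let $Y$ be the list of the values $\eta^{\ge b}_t$ at finitely many fixed times $t\in[0,T]$. Then
\[
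I\big(Y;\eta_T^{<0}\mid\eta_T^{\ge0}\big)\le CTe^{-b/\sqrt T},
\]
where $C$ does not depend on $N$, $b$, $T$ or the chosen times.
\end{lemma}

\begin{proof}
Let $Y_t$ be the part of $Y$ observed by time $t$, and set $K_x(t)=I(Y_t;\eta_t^{<x}\mid\eta_t^{\ge x})$. For $x\le b$, a new observation is a function of $\eta_t^{\ge x}$. So $K_x(0)=0$, and $K_x$ does not jump at the observation times.

To each possible value of $Y_t$ we associate the function $h(\xi)$ equal to its probability given $\eta_t=\xi$. We write $\sum_h$ for the sum over these values, so that $\sum_hh=1$. By reversibility, $\partial_th=Lh$ between observation times. Let $h_x$ be the conditional expectation of $h$ under $\mu$ given the sites in $[x,N]$. Then
\[
K_x=\sum_h\mu\Big(h\log\frac h{h_x}\Big),\qquad
K_x'=\sum_h\sum_y\mu\Big(L_yh\,\log\frac h{h_x}\Big).
\]
We may assume that $h>0$. Otherwise we add a small constant to each $h$, and let it tend to zero after integrating the final differential inequality between two observation times.

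Put $A=(\min\nu)^{-R}$. Then $h_y\le Ah_x$ whenever $x-R\le y\le x$. Define $\cE_y(f,f')=-\mu(fL_yf')$, $\cE_y(f)=\cE_y(f,f)$, and
\[
D_y=\sum_h\cE_y(\sqrt h),\qquad
\Delta_x=K_{x+R}-K_x=\sum_h\mu\Big(h_x\log\frac{h_x}{h_{x+R}}\Big).
\]
Both quantities lie in $[0,C]$. We estimate the term $\mu(L_yh\log(h/h_x))$ in three cases.

\emph{Case $y\ge x$.} The term is the derivative at $s=0$ of the relative entropy of $e^{sL_y}h$ with respect to $e^{sL_y}h_x$. It is therefore at most $0$.

\emph{Case $y<x-R$.} The transitions of $L_y$ do not change $h_x$. The term equals $-\cE_y(h,\log h)$, which is at most $-4\cE_y(\sqrt h)$.

\emph{Case $x-R\le y<x$.} The function $L_y\log h_x$ depends only on the sites in $[y,N]$, so $\cE_y(h,\log h_x)=\cE_y(h_y,\log h_x)$. By convexity, $\cE_y(h,\log h)\ge\cE_y(h_y,\log h_y)$ and $\cE_y(\sqrt h)\ge\cE_y(\sqrt{h_y})$. So the term is at most $\cE_y(h_y,\log(h_x/h_y))$. We claim that positive numbers with $s\le At$ and $s'\le At'$ satisfy
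\begin{equation}\label{e:point}
(s'-s)\log\frac{t's}{ts'}\le4\sqrt A\,\big|\sqrt{s'}-\sqrt s\big|\,\big|\sqrt{t'}-\sqrt t\big| .
\end{equation}
By symmetry we may assume that $s'>s$, and then that the logarithm is positive. Use $s'-s\le2\sqrt{s'}(\sqrt{s'}-\sqrt s)$ and $\log z\le2(\sqrt z-1)$. The left side of \eqref{e:point} is then at most
\[
4(\sqrt{s'}-\sqrt s)\big(\sqrt{s/t}\,\sqrt{t'}-\sqrt{s'}\big)\le4(\sqrt{s'}-\sqrt s)\sqrt{s/t}\,(\sqrt{t'}-\sqrt t),
\]
which proves the claim. By \eqref{e:point} and Cauchy--Schwarz, the term is at most $C\,\cE_y(\sqrt h)^{1/2}\cE_y(\sqrt{h_x})^{1/2}$. The transitions of $L_y$ do not change $h_{x+R}$, and the squared Hellinger distance is at most the relative entropy. Hence
\[
\cE_y(\sqrt{h_x})=\cE_y\big(\sqrt{h_x}-\sqrt{h_{x+R}}\big)
\le C\mu\Big(\big(\sqrt{h_x}-\sqrt{h_{x+R}}\big)^2\Big)\le C\mu\Big(h_x\log\frac{h_x}{h_{x+R}}\Big).
\]

Summing over $h$ and using Cauchy--Schwarz again, we obtain, for $0\le x\le b$,
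\begin{equation}\label{e:flux}
K_x'\le-4\sum_{y<x-R}D_y+C\sum_{y=x-R}^{x-1}\sqrt{D_y\Delta_x}.
\end{equation}
Let $\omega=T^{-1/2}$, $w_x=e^{-\omega x}$ for $0\le x\le b$, and $w_{b+1}=0$. Since $K_x$ is nondecreasing in $x$,
\[
W:=\sum_{x=0}^b(w_x-w_{x+1})K_x=K_0+\sum_{x=1}^bw_x(K_x-K_{x-1})\ge K_0 .
\]
Multiply \eqref{e:flux} by $w_x-w_{x+1}$ and sum over $x$. The negative terms contribute at most $-4\sum_{y=-R}^{b-R-1}w_{y+R+1}D_y$. The positive terms with $x>b-R$ contribute at most $Ce^{-\omega b}$. For $x\le b-R$ and $x-R\le y<x$ we have $w_x-w_{x+1}\le\omega w_x$ and $w_x\le e^Rw_{y+R+1}$, so
\[
C(w_x-w_{x+1})\sqrt{D_y\Delta_x}\le\frac4R\,w_{y+R+1}D_y+C'\omega^2w_x\Delta_x .
\]
Each $y$ occurs for at most $R$ values of $x$, and $\sum_{x=0}^{b-R}w_x\Delta_x\le CW$. Thus $W'\le C\omega^2W+Ce^{-\omega b}$. Since $W(0)=0$ and $\omega^2T=1$, Gronwall's inequality finishes the proof.
\end{proof}

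\begin{proof}[Proof of Theorem~\ref{t:local}]
By reversibility, Lemma~\ref{l:info} also holds with $\eta_0$ in place of $\eta_T$. Pinsker's inequality then gives
\[
\Big(\EE\big\|\PP(Y\in\cdot\mid\eta_0)-\PP(Y\in\cdot\mid\eta_0^{\ge0})\big\|_{\rm TV}\Big)^2\le CTe^{-b/\sqrt T}.
\]
The bound remains true if $Y$ is restricted to a fixed finite set of sites. As $N\to\infty$, the law of this restriction converges to its infinite-volume version, uniformly in the initial configuration \cite{Lig}. So the bound holds on $\Z$ for every finite set of points in $[b,\infty)\times[0,T]$. Let these sets increase to a countable set that determines the whole history, and take $b=\lceil T^{\zeta_\circ}\rceil$. This proves \eqref{e:LOC}.
\end{proof}

\subsection{Locality of the zero-range process}

Let $\eta'_0$ agree with $\eta_0$ on $[0,\infty)$ and be sampled independently from $\nu$ at the other sites. By convexity, under any coupling of the two evolutions the left side of \eqref{e:LOC} is at most
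\begin{equation}\label{e:disc}
\PP\big(\eta_t(x)\ne\eta'_t(x)\text{ for some }t\in[0,T]\text{ and }x\ge ct+T^{\zeta_\circ}\big).
\end{equation}

We use the basic coupling \cite{And}. Site $x$ carries $|\eta_t(x)-\eta'_t(x)|$ discrepancies. At rate $|g(\eta_t(x))-g(\eta'_t(x))|$, a uniformly chosen one moves to a uniformly chosen neighbor. Discrepancies of opposite signs annihilate, and none is created. Each discrepancy, stopped when it is annihilated, is thus a martingale with jumps $\pm1$ at total rate at most $\Gamma_+$. The exponential supermartingale with parameter $T^{-1/2}$ shows that it travels a distance $\ell$ by time $T$ with probability at most $Ce^{-\ell/\sqrt T}$. So \eqref{e:disc} is at most
\[
C\rho\sum_{k\ge1}e^{-(k+T^{\zeta_\circ})/\sqrt T}=O(T^{-\infty}).
\]
Together with Section~\ref{ss:rel}, this proves Proposition~\ref{p:ZR}.\qed

\subsection{Locality of the asymmetric exclusion process}\label{ss:asep}

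The case $p=q$ is covered by Theorem~\ref{t:local}, so let $p\ne q$. Let $Q_t$ be the displacement of a second-class particle when all other sites are initially Bernoulli$(\rho)$. The next lemma is a weak form of a tail estimate of Landon and Sosoe \cite{LS}. We include a short proof, valid also for $p\in\{0,1\}$. Like theirs, it combines an exponential identity of the kind used in \cite{EJS} with a labeling argument in the style of \cite{BS}.

\begin{lemma}\label{l:second}
For $\chi\in(2/3,1)$ we have $\PP(|Q_t-ct|>t^\chi)=O(t^{-\infty})$.
\end{lemma}

\begin{proof}
By reflection and particle-hole symmetry, it suffices to take $p>q$ and bound the upper tail. Put $x=\lfloor ct+t^\chi\rfloor$ and $\varrho(s)=e^s/(1+e^s)$. Let $\mu_{s,s'}$ be the product measure with density $\varrho(s)$ on $(-\infty,0]$ and $\varrho(s')$ on $[1,\infty)$. Let $J$ be the net number of particles that cross the space-time segment from $(\frac12,0)$ to $(x+\frac12,t)$ from left to right. We claim that, starting from $\mu_{s,s'}$,
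\begin{equation}\label{e:EJS}
\EE e^{(s'-s)J}=\exp\int_s^{s'}F(y)\,\dd y,\qquad\text{where }F=t(p-q)\varrho(1-\varrho)-x\varrho .
\end{equation}

To see this, work on $[-N,N]$ with reservoirs. Particles enter at $-N$ at rate $p\varrho(s)$ and leave there at rate $q(1-\varrho(s))$. They enter at $N$ at rate $q\varrho(s')$ and leave there at rate $p(1-\varrho(s'))$. Weight each path by $e^{(s'-s)J_0}$, where $J_0$ is the current through the bond $(0,1)$. Apply the weighted forward generator to $\mu_{s,s'}$ and divide by $(p-q)\mu_{s,s'}(\xi)$. Each bond $(y,y+1)$ contributes $\xi(y+1)-\xi(y)$, and the reservoirs contribute $\xi(-N)-\varrho(s)$ and $\varrho(s')-\xi(N)$. The sum is the constant $\varrho(s')-\varrho(s)$. Letting $N\to\infty$, we get for local $f$
\[
\EE\big[e^{(s'-s)J_0}f(\eta_t)\big]=e^{t(p-q)(\varrho(s')-\varrho(s))}\mu_{s,s'}(f).
\]
Now $J=J_0-\sum_{y=1}^x\eta_t(y)$ for $x\ge0$, and $J=J_0+\sum_{y=x+1}^0\eta_t(y)$ for $x<0$. This gives \eqref{e:EJS}.

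Choose $s$ with $\varrho(s)=\rho$, and let $\omega$ be a small multiple of $t^{\chi-1}$. On $[s-2\omega,s]$ we then have
\begin{equation}\label{e:Fprime}
F'=\varrho(1-\varrho)\big(t(p-q)(1-2\varrho)-x\big)\le-\delta t^\chi .
\end{equation}
Run three processes $\xi^1\ge\xi^2\ge\xi^3$ under the basic coupling, started from $\mu_{s,s}$, $\mu_{s-\omega,s}$ and $\mu_{s-\omega,s-2\omega}$. Let $J^2,J^3$ be the currents $J$ of the last two. By Cauchy--Schwarz, \eqref{e:EJS} and \eqref{e:Fprime},
\begin{equation}\label{e:CS}
\EE e^{\omega(J^2-J^3)/2}\le\exp\Big(\frac12\int_{s-\omega}^s\big(F(y)-F(y-\omega)\big)\dd y\Big)\le e^{-\delta t^{3\chi-2}}.
\end{equation}
All particles of $\xi^2-\xi^3$ start in $[1,\infty)$. So $J^3-J^2$ is the number of them in $(-\infty,x]$ at time $t$.

Condition on $\xi^1_0(1)=0$, and let $\xi^0$ be the process with one more particle at site $1$. The discrepancy $\xi^0-\xi^1$ is a second-class particle, with position $1+Q_t$. Label the particles of $\xi^0-\xi^3$ by $\Z$ in a way that preserves their order, starting with label $0$ at site $1$. Let $i_t$ be the label at position $1+Q_t$, and let $S_t$ be the set of labels occupied by $\xi^2-\xi^3$. Then $i_0=0$ and $S_0=\N$.

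The pair $(i_t,S_t)$ changes only when a clock rings between two adjacent labeled particles. Such rings do not affect $(\xi^0,\xi^3)$. Hence, given $(\xi^0,\xi^3)$, the set $S_t$ is an exclusion process on the labels, with rates $p$ and $q$, in which each bond is open only at prescribed times. Across open bonds, $i_t$ jumps right at rate $q$ and left at rate $p$.

Suppose that $q>0$. For each single bond, the measure $(q/p)^i$ is reversible for $i_t$, and the product measure with odds $(p/q)^i$ at label $i$ is reversible for $S_t$. Both measures are therefore invariant, and both give positive mass to the initial state. It follows that, for $k\in\N$,
\[
\PP(i_t\ge k)+\PP(\inf S_t\le-k)\le C(q/p)^k .
\]
When $q=0$ this is trivial.

If neither of these events occurs and $1+Q_t>x$, then $J^3-J^2\le2k$. Take $k=\lceil1/\omega\rceil$ and use \eqref{e:CS}. We obtain
\[
(1-\rho)\PP(1+Q_t>x)\le e^{\omega k}e^{-\delta t^{3\chi-2}}+C(q/p)^k=O(t^{-\infty}).\qedhere
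\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ASEP}]
By Section~\ref{ss:rel} it remains to bound \eqref{e:disc}, and we use the basic coupling. Pass from $\eta_0$ to $\eta'_0$ by replacing the values at $-1,-2,\dots$ one at a time. The corresponding evolutions converge locally to $\eta'$. Two consecutive initial configurations differ at most at one site $-k$, and elsewhere they are Bernoulli$(\rho)$. So \eqref{e:disc} is at most
\[
\sum_{k\ge1}\PP\Big(\sup_{t\le T}(Q_t-ct)\ge T^{\zeta_\circ}+k\Big).
\]
The second-class particle jumps at rate at most $2$, so the terms with $k>T^2$ add up to $O(T^{-\infty})$. For the others, apply Lemma~\ref{l:second} with $\chi\in(2/3,\zeta_\circ)$ at the integer times in $[\sqrt T,T]$. Use the bound on the jump rate before and between these times. Each term is then $O(T^{-\infty})$, uniformly in $k$, and \eqref{e:LOC} follows.
\end{proof}

\end{document}
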